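# A short proof of uniqueness of tangent flows for Lagrangian surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ghosh proved that a zero-Maslov Lagrangian mean curvature flow in $\mathbb C^2$ with bounded mean curvature has a unique tangent flow at each singular point. We deduce this from one elementary inequality for the Gaussian area of a smooth Lagrangian surface. The proof gives a rate of convergence and does not use the Maslov condition. A separate supplement shows that, for zero-Maslov flows, a bound on the Lagrangian angle can replace the bound on the mean curvature.

## 1. Introduction

Let $(L_t)_{0\le t<T}$ be a smooth, properly immersed mean curvature flow of Lagrangian surfaces without boundary in $\mathbb C^2$, with $T<\infty$. Fix $x_0\in\mathbb C^2$. Areas are counted with multiplicity.

We keep the standing assumption of bounded area ratios made in [G, §2.2] and [N]: for $t$ near $T$,
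$$\operatorname{Area}(L_t\cap B_R(x_0))\le AR^2\qquad\text{for all }R>0.$$
This holds whenever $L_0$ is closed or has at most quadratic area growth.

A *tangent flow* at $(x_0,T)$ is a limit of the flows
$$\lambda\,(L_{T+s/\lambda^2}-x_0),\qquad s<0,$$
along a sequence $\lambda\to\infty$. The limit is a Brakke flow, that is, a family of Radon measures, and the area measures converge to it at each time $s$. Let $\mu_\tau$ be the area measure of the rescaled surface
$$\Sigma_\tau=e^{\tau/2}(L_{T-e^{-\tau}}-x_0).$$

**Theorem 1.** *Suppose that $|H|\le\Lambda$ along the flow. Then the tangent flow at $(x_0,T)$ is unique. Moreover, there are a Radon measure $\mu$ and a constant $\alpha=\alpha(A)>0$ such that, as $\tau\to\infty$,*
$$\int\phi\,d\mu_\tau=\int\phi\,d\mu+O(e^{-\alpha\tau})\qquad\text{for each }\phi\in C^1_c(\mathbb C^2).$$

### Previous results

Neves [N] showed that tangent flows of zero-Maslov flows with bounded Lagrangian angle are finite unions of special Lagrangian cones. Under rationality or exactness hypotheses, uniqueness is known for certain unions of transverse planes of multiplicity one. This is due to Lotay–Schulze–Székelyhidi [LSS], Li–Székelyhidi [LS] and Chang–Qiu–Zhang [CQZ]. For general flows with bounded mean curvature, Stolarski [St] proved uniqueness when one tangent flow is a regular cone of multiplicity one.

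Ghosh [G, Theorem 1.1] proved the uniqueness statement of Theorem 1 for zero-Maslov flows, with no restriction on multiplicity. His is the only earlier proof known to us. It constructs a varifold and a current at time $T$, separates the flow into local components, and shows that each limit current is almost minimizing. It then identifies the tangent flows with the tangent cones of the varifold and of the current. Finally, it applies White's epiperimetric inequality [W], adapting De Lellis–Spadaro–Spolaor [DSS].

### What is new

Our proof of Theorem 1 occupies Sections 2 and 3 and takes place entirely on smooth surfaces. Besides Sard's theorem, the coarea formula and the divergence theorem, it uses only the identity $H=i\nabla\theta$ and Huisken's monotonicity formula. It needs no currents, compactness theorems, classification of cones or epiperimetric inequality. The new ingredient is Proposition 3. The rate and the removal of the Maslov hypothesis come at no extra cost.

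The same computation leads to a second result, which to our knowledge is also new. It is proved in Section 4 and plays no part in the proof of Theorem 1.

**Theorem 2.** *Suppose that the flow is zero-Maslov with uniformly bounded Lagrangian angle. Then the tangent flow at $(x_0,T)$ is unique, with no assumption on $H$.*

The Lagrangian angle solves the heat equation, so Theorem 2 covers all closed zero-Maslov flows in $\mathbb C^2$.

Deducing convergence from a gradient inequality is the method of Łojasiewicz and Simon [Si], applied to tangent flows in [Sc, CM]. Proposition 3 is analogous to Topping's quantization estimate for almost harmonic maps [T]. Its proof compares a spherical slice with great circles, an idea that also underlies the epiperimetric inequalities of White [W] and Rivière [R].

### Notation

A dot denotes the real inner product. The position vector splits into tangential and normal parts as $x=x^\top+x^\perp$. For a surface $\Sigma$, put
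$$\rho=\frac{e^{-|x|^2/4}}{4\pi},\qquad F=\int_\Sigma\rho,\qquad V=H+\frac{x^\perp}{2},\qquad q=|H|^2+|x^\perp|^2,$$
and write $\|X\|^2=\int_\Sigma|X|^2\rho$. Constants $C$ depend only on $A$. The area bound gives $F+\|x\|\le C$.

An oriented orthonormal basis of a Lagrangian plane is a unitary basis of $\mathbb C^2$. Its complex determinant is $e^{i\theta}$, where $\theta$ is the Lagrangian angle. Locally on any Lagrangian surface, $H=i\nabla\theta$ [HL].

If a tangent vector field and its divergence are both integrable, the divergence theorem has no boundary term at infinity. This follows by multiplying the field by a cutoff $\chi(x/R)$ and letting $R\to\infty$.

## 2. An inequality for the Gaussian area

**Proposition 3.** *Let $\Sigma$ be a properly immersed Lagrangian surface in $\mathbb C^2$ with $\operatorname{Area}(\Sigma\cap B_R)\le AR^2$ for all $R>0$. Then*
$$|\sin 2\pi F|\le C\int_\Sigma\big(|H|^2+|x^\perp|^2\big)\rho .$$

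The idea is to slice $\Sigma$ by a sphere. Each curve in the slice is a closed orbit of a perturbed harmonic oscillator, and the periods add up to approximately $2\pi F$.

*Proof.* We may assume that $\int q\rho<\infty$.

**Step 1: the slice.** For a regular value $r\in(1,2)$ of $|x|$, the set $\Gamma_r=\Sigma\cap\partial B_r$ is a finite, possibly empty, union of closed curves on which $x^\top\ne0$. Give it the measure $d\sigma=d\ell/|x^\top|$, where $d\ell$ is arclength. Since $|\nabla|x||=|x^\top|/|x|$, the coarea formula gives
$$\int_1^2\int_{\Gamma_r}g\,d\sigma\,dr\le\int_{\Sigma\cap B_2}g\qquad\text{for }g\ge0.$$
Apply this to $g=1$ and $g=q$. By Sard's theorem and Markov's inequality, we can fix a regular value $r\in(1,2)$ such that $\Gamma=\Gamma_r$ satisfies
$$P:=\int_\Gamma d\sigma\le12A,\qquad Q:=\int_\Gamma q\,d\sigma\le3\int_{\Sigma\cap B_2}q.\tag{1}$$

**Step 2: $P$ is close to a multiple of $\pi$.** Let $K(z_1,z_2)=(-\bar z_2,\bar z_1)$ be the usual quaternionic structure on $\mathbb C^2$. It is a conjugate-linear isometry with $K^2=-1$. For a unit vector $e$, the pair $(e,Ke)$ is a unitary basis of determinant $1$. In particular, $Ke$ is orthogonal to $e$ and $ie$. It also follows that any oriented orthonormal basis of a Lagrangian plane satisfies $e_2=e^{i\theta}Ke_1$.

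Let $x(\sigma)$, $0\le\sigma\le p$, run once around a component of $\Gamma$ with speed $|x^\top|$. The orthogonal frame $(x^\top,\dot x)$ orients $\Sigma$ near this curve. Choosing $\theta(\sigma)$ continuously, we have
$$\dot x=e^{i\theta}Kx^\top,\qquad|\dot\theta|\le2|H|,\qquad\theta(p)-\theta(0)\in2\pi\mathbb Z.$$
Put $y=e^{-i\theta/2}x$, so that $|y|=r$ and $y(p)=\pm y(0)$. Substituting $x^\top=x-x^\perp$ gives
$$\dot y=Ky+w,\qquad w=-K\big(e^{-i\theta/2}x^\perp\big)-\tfrac12\dot\theta\,iy.$$
The error $w$ is of first order, but its component along $Ky$ is quadratic:
$$|w|\le|x^\perp|+2|H|\le\sqrt{5q},\qquad w\cdot Ky=-|x^\perp|^2.$$

Now let $z=e^{-\sigma K}y$, where $e^{-\sigma K}=\cos\sigma-(\sin\sigma)K$ is an isometry commuting with $K$. Then
$$|\dot z|=|w|,\qquad\dot z\cdot Kz=-|x^\perp|^2,\qquad z(p)=\pm e^{-pK}z(0).$$
Hence
$$\mp r^2\sin p=\big(z(p)-z(0)\big)\cdot Kz(0)=\int_0^p\dot z\cdot Kz\,d\sigma-\int_0^p\dot z\cdot K\big(z-z(0)\big)\,d\sigma.$$
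Since $r>1$, the Cauchy–Schwarz inequality gives
$$|\sin p|\le\int_0^p|x^\perp|^2d\sigma+\Big(\int_0^p|w|\,d\sigma\Big)^2\le(1+5p)\int_0^pq\,d\sigma.$$
Sum over the components, using $|\sin(a+b)|\le|\sin a|+|\sin b|$. We obtain
$$|\sin P|\le(1+5P)\,Q.\tag{2}$$

**Step 3: $P$ is close to $2\pi F$.** Write $u=|x|^2$ and set
$$\psi(u)=\begin{cases}(1-e^{-u/4})/u,&u<r^2,\\ -e^{-u/4}/u,&u>r^2.\end{cases}$$
This function is smooth at $u=0$ and drops by $r^{-2}$ at $u=r^2$. On either side of $\Gamma$ we have $2(u\psi)'=2\pi\rho$ and $|\psi|+|\psi'|\le C\rho$. Since $\operatorname{div}x^\top=2+H\cdot x^\perp$ and $|x^\top|^2=u-|x^\perp|^2$,
$$\operatorname{div}(\psi x^\top)=2\pi\rho+E,\qquad E:=\psi\,H\cdot x^\perp-2\psi'|x^\perp|^2,\qquad |E|\le Cq\rho.\tag{3}$$
Apply the divergence theorem on both sides of $\Gamma$ and add:
$$2\pi F+\int_\Sigma E=\frac1{r^2}\int_\Gamma|x^\top|\,d\ell=P-\frac1{r^2}\int_\Gamma|x^\perp|^2d\sigma.$$
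Thus $|2\pi F-P|\le Q+\int|E|$. Together with (1) and (2), this gives
$$|\sin2\pi F|\le C\int_{\Sigma\cap B_2}q+\int_\Sigma|E|\le C\int_\Sigma q\rho.\tag{4}$$
This proves the proposition. ∎

## 3. Proof of Theorem 1

The surfaces $\Sigma_\tau$ move with normal velocity $V$. Hence, for $\phi\in C^1_c(\mathbb C^2)$,
$$\frac d{d\tau}\int_{\Sigma_\tau}\phi\rho=\int_{\Sigma_\tau}\big(D\phi\cdot V-\phi|V|^2\big)\rho.\tag{5}$$
Write $F(\tau)$ for the Gaussian area of $\Sigma_\tau$, and put $v(\tau)=\|V\|$. Huisken's monotonicity formula [H] states that
$$F(a)-F(b)=\int_a^bv^2\,d\tau.$$
In the noncompact case it follows from (5) and the area bound by taking $\phi=\chi(x/R)^2$ and letting $R\to\infty$. So $F$ decreases to a limit $F_\infty$, and
$$G(\tau):=F(\tau)-F_\infty=\int_\tau^\infty v^2.$$

On $\Sigma_\tau$ we have $|H|\le\Lambda e^{-\tau/2}$ and $q\le8|V|^2+9|H|^2$. Proposition 3 therefore gives a constant $C_0=C_0(A)\ge2$ such that
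$$|\sin2\pi F|\le C_0\big(v^2+\Lambda^2e^{-\tau}\big).$$
The right side is integrable in $\tau$, so $\sin2\pi F_\infty=0$. Consequently, for almost every large $\tau$,
$$G\le\sin2\pi G=|\sin2\pi F|\le C_0\big(-G'+\Lambda^2e^{-\tau}\big).$$
It follows that $(e^{\tau/C_0}G)'\le\Lambda^2e^{-\tau/2}$. Hence $G=O(e^{-2\alpha\tau})$ with $\alpha=1/(2C_0)$. By Cauchy–Schwarz on unit intervals,
$$\int_\tau^\infty v\le\sum_{j\ge0}G(\tau+j)^{1/2}=O(e^{-\alpha\tau}).$$

Applying (5) to $\phi/\rho$ gives
$$\Big|\frac d{d\tau}\int\phi\,d\mu_\tau\Big|\le C_\phi\,(v+v^2).\tag{6}$$
So $\int\phi\,d\mu_\tau$ converges at the stated rate. The measures $\mu_\tau$ have uniformly bounded mass on each ball, so they converge to a Radon measure $\mu$.

Finally, for each $s<0$,
$$\lambda\,(L_{T+s/\lambda^2}-x_0)=\sqrt{-s}\;\Sigma_{\log(\lambda^2/|s|)}.$$
The time-$s$ slice of every tangent flow is therefore the dilation of $\mu$ by $\sqrt{-s}$, whichever sequence $\lambda\to\infty$ is used. ∎

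## 4. Supplement: flows with no mean curvature bound

This section proves Theorem 2. We need one more standard tool, the Michael–Simon inequality [MS]. For a compactly supported Lipschitz function $\eta\ge0$ on an immersed surface, it states that
$$\int\eta^2\le C\Big(\int\big(|\nabla\eta|+\eta|H|\big)\Big)^2.$$

**Proposition 4.** *Let $\Sigma$ be as in Proposition 3, with a single-valued Lagrangian angle satisfying $|\theta|\le A$. There are positive constants $\varepsilon_0$ and $C_1$, depending only on $A$, such that if $0<\varepsilon\le\varepsilon_0$ and $\|V\|\le\varepsilon$, then*
$$|\sin2\pi F|\le\frac{C_1\,\varepsilon}{(\log\varepsilon)^2}.$$

*Proof.* **Step 1: a short range of angles carries little energy.** This step quantifies the known fact that zero-Maslov self-shrinkers are minimal cones; compare [N].

We have $\operatorname{div}\big(\rho\,(ix)^\top\big)=\rho\,V\cdot ix$ and $\nabla\theta\cdot ix=-H\cdot x^\perp$. For smooth $f$, integrating the divergence of $f(\theta)\rho\,(ix)^\top$ therefore gives
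$$\int f'(\theta)\,(H\cdot x^\perp)\,\rho=\int f(\theta)\,(V\cdot ix)\,\rho.$$
All terms are integrable because $\theta$ is bounded and $\|V\|$, $\|x\|$, and hence $\|H\|$, are finite.

Let $S\subset\mathbb R$ be a finite union of nondegenerate compact intervals, of total length $|S|$. Choose $f$ with $\mathbf 1_S\le f'\le1$ and $|f|\le2|S|$. Since $q\le4|V|^2-4H\cdot x^\perp$, we obtain
$$\int_{\{\theta\in S\}}q\rho\le4\varepsilon^2+C|S|\varepsilon.\tag{7}$$
Taking $S=[-A,A]$ gives
$$\int_\Sigma q\rho\le C\varepsilon.\tag{8}$$

**Step 2: a short range of angles carries almost all the area.** Put $\delta=\varepsilon^{1/4}$ and $R=|\log\delta|^{1/2}$, and take $\varepsilon_0$ so small that $R\ge7$. On $B_{2R}$ we have $\rho\ge\delta/(4\pi)$, so (8) gives
$$\int_{\Sigma\cap B_{2R}}|H|^2\le C\delta^3.$$
For $c\in\delta\mathbb Z\cap[-A,A]$ and $k=1,\dots,7$, define on $\Sigma$
$$d_c=\max\{|x|-R,\ |\theta-c|/\delta\},\qquad a_k(c)=\operatorname{Area}\{d_c<k\}.$$
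Then $|\nabla d_c|\le1+|H|/\delta$. For $k\le6$, apply the Michael–Simon inequality to $\eta=\min\{1,(k+1-d_c)_+\}$, and then use Cauchy–Schwarz:
$$a_k\le C\Big(\int_{\{d_c<k+1\}}\big(1+|H|/\delta\big)\Big)^2\le Ca_{k+1}(a_{k+1}+\delta).$$

Call $c$ *light* if $a_7(c)\le\delta^{1/2}$, and *heavy* otherwise. For light $c$, the last inequality gives successively
$$a_6\le C\delta,\quad a_5\le C\delta^2,\quad\dots,\quad a_1\le C\delta^6.$$
The sets $\{d_c<7\}$ lie in $B_{2R}$, and each point belongs to at most $14$ of them. So there are at most $CR^2\delta^{-1/2}$ heavy values. Let $S$ be the union of the intervals $[c-\delta,c+\delta]$ over heavy $c$. Then $|S|\le CR^2\delta^{1/2}$.

The part of $\Sigma\cap B_R$ where $\theta\notin S$ is covered by at most $C/\delta$ sets $\{d_c<1\}$ with $c$ light. Its area is therefore at most $C\delta^5$. On it we have $q\le2|V|^2+2R^2$. Using (7) on the remaining part,
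$$\int_{\Sigma\cap B_R}q\rho\le6\varepsilon^2+CR^2\big(\delta^{1/2}\varepsilon+\delta^5\big)\le CR^2\varepsilon^{9/8}.\tag{9}$$

**Step 3: the tail.** For $|x|\ge R$ we have $\psi=-4\pi\rho/u$ and $\psi'=-\psi/4-\psi/u$. There the error term in (3) equals
$$E=-4\pi\rho\left(\frac{V\cdot x^\perp}{|x|^2}+\frac{2|x^\perp|^2}{|x|^4}\right).$$
Insert this in the first inequality of (4), and use (8) and (9):
$$|\sin2\pi F|\le C\Big(\int_{\Sigma\cap B_R}q\rho+\|V\|\,\|x^\perp\|+\frac{\|x^\perp\|^2}{R^4}\Big)\le C\Big(R^2\varepsilon^{9/8}+\varepsilon^{3/2}+\frac{\varepsilon}{R^4}\Big).$$
Since $R^2=|\log\varepsilon|/4$, the proposition follows. ∎

*Proof of Theorem 2.* Enlarge $A$ so that $|\theta|\le A$, and use the notation of Section 3. By (6) and the end of that section, it suffices to show that $\int^\infty v<\infty$. This is clear if $G$ vanishes at some time, so assume $G>0$. We follow the standard Kurdyka–Łojasiewicz argument [K].

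Since $v^2$ is integrable, $v\to0$ along a sequence of times. Proposition 4 then gives $\sin2\pi F_\infty=0$. Hence $G\le|\sin2\pi F|$ for large $\tau$.

Put $\varepsilon=G(\log G)^2/(8C_1)$. For large $\tau$ we have $\varepsilon\le\sqrt G\le\varepsilon_0$, so $(\log\varepsilon)^2\ge(\log G)^2/4$. If $v\le\varepsilon$, Proposition 4 would give $G\le G/2$. Therefore $v>\varepsilon$, and for almost every large $\tau$,
$$-\frac d{d\tau}\frac1{|\log G|}=\frac{v^2}{G(\log G)^2}\ge\frac v{8C_1}.$$
Integrating shows that $\int^\infty v<\infty$. ∎

## References

[CM] T. H. Colding, W. P. Minicozzi II, *Uniqueness of blowups and Łojasiewicz inequalities*, Ann. of Math. 182 (2015), 221–285.

[CQZ] S.-C. Chang, H. Qiu, L. Zhang, *Two-plane tangent flows and angle concentration for Legendrian and Lagrangian mean curvature flow*, arXiv:2612.01630.

[DSS] C. De Lellis, E. Spadaro, L. Spolaor, *Uniqueness of tangent cones for two-dimensional almost-minimizing currents*, Comm. Pure Appl. Math. 70 (2017), 1402–1421.

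[G] S. Ghosh, *Lagrangian mean curvature flow of surfaces with mean curvature bound*, arXiv:2503.22918.

[H] G. Huisken, *Asymptotic behavior for singularities of the mean curvature flow*, J. Differential Geom. 31 (1990), 285–299.

[HL] R. Harvey, H. B. Lawson, Jr., *Calibrated geometries*, Acta Math. 148 (1982), 47–157.

[K] K. Kurdyka, *On gradients of functions definable in o-minimal structures*, Ann. Inst. Fourier 48 (1998), 769–783.

[LS] Y. Li, G. Székelyhidi, *Singularity formations in Lagrangian mean curvature flow*, arXiv:2410.22172.

[LSS] J. D. Lotay, F. Schulze, G. Székelyhidi, *Neck pinches along the Lagrangian mean curvature flow of surfaces*, arXiv:2208.11054.

[MS] J. H. Michael, L. M. Simon, *Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$*, Comm. Pure Appl. Math. 26 (1973), 361–379.

[N] A. Neves, *Singularities of Lagrangian mean curvature flow: zero-Maslov class case*, Invent. Math. 168 (2007), 449–484.

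[R] T. Rivière, *A lower-epiperimetric inequality for area-minimizing surfaces*, Comm. Pure Appl. Math. 57 (2004), 1673–1685.

[Sc] F. Schulze, *Uniqueness of compact tangent flows in mean curvature flow*, J. Reine Angew. Math. 690 (2014), 163–172.

[Si] L. Simon, *Asymptotics for a class of non-linear evolution equations, with applications to geometric problems*, Ann. of Math. 118 (1983), 525–571.

[St] M. Stolarski, *On the structure of singularities of weak mean curvature flows with mean curvature bounds*, arXiv:2311.16262.

[T] P. Topping, *Repulsion and quantization in almost-harmonic maps, and asymptotics of the harmonic map flow*, Ann. of Math. 159 (2004), 465–534.

[W] B. White, *Tangent cones to two-dimensional area-minimizing integral currents are unique*, Duke Math. J. 50 (1983), 143–160.
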